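\documentclass{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\F}{{\mathbf F}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Wildly ramified torsion on an elliptic curve]{Wildly ramified torsion on an elliptic curve and the non-existence of companion forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $p\geq 5$ be a prime of good ordinary reduction for an elliptic curve $E$ over $\Q$. We call $p$ \emph{tame} for $E$ if $\Q(E[p])$ is tamely ramified at $p$, and \emph{wild} otherwise. The tame primes are those for which $E$ acquires a point of order $p$ over an unramified extension of $\Q_p$. A curve with complex multiplication has no wild primes. For other curves one expects the opposite.

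\begin{conjecture}\label{conj:main}
If $E$ does not have complex multiplication, then the wild primes for $E$ have density one.
\end{conjecture}

To our knowledge, no specific curve has been shown to have even infinitely many wild primes. We give a curve for which they have positive lower density. The proof is unconditional.

\begin{theorem}\label{thm:main}
Let $E$ be the elliptic curve
\[
y^2+3xy-y=x^3
\]
of conductor $54$, or any elliptic curve over $\Q$ isogenous to it over $\bar\Q$. For $c=1$ and for $c=5$,
\[
\liminf_{x\to\infty}\frac{\#\{p\leq x\,;\ p\equiv c \bmod 6,\ p\text{ is wild for }E\}}{\pi(x)}\geq\frac{43}{900}.
\]
In particular, the wild primes for $E$ have lower density greater than $0.095$.
\end{theorem}

Our starting point is the conjecture of David and Weston \cite{DW} that, for fixed $d$, a non-CM curve has a point of order $p$ over an extension of $\Q_p$ of degree at most $d$ for only finitely many $p$. They proved this on average over $E$, and Gamzon \cite{Gamzon} proved an analogue for certain abelian surfaces. The conjecture rests on two heuristics. The first is that $a_p(E)^d\equiv1\pmod p$ is rare. The second is that $p$ is tame with probability $1/p$, since tameness singles out one of the $p$ lifts of a curve from $\F_p$ to $\Z/p^2$. The second heuristic is the source of Conjecture~\ref{conj:main}, and it is the one which fails for CM curves. It concerns $E$ modulo $p^2$ and is the elliptic counterpart of the heuristic for the Wieferich congruence $2^{p-1}\equiv1\pmod{p^2}$.

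The infinitude of non-Wieferich primes was itself proved only recently, by Bachmann \cite{Bachmann}, using a determinant method of Matsusaka \cite{Matsusaka}. Ogarko \cite{Ogarko} has since obtained lower density greater than $1/3$. Those arguments start from expressions for Fermat quotients and Bernoulli numbers as harmonic sums. We use the same general principle: a congruence which holds at too many primes makes some non-zero rational number too divisible for its size. The construction, however, is different. We show that $p$ is tame exactly when a truncated ${}_3F_2$ series vanishes modulo $p$, and that this removes $p$ from the denominators of a sequence satisfying a second order recurrence. We then estimate the sequence at every place of $\Q$ and apply the product formula. The bookkeeping resembles that in the work of Rhin and Viola \cite{RV} on $\zeta(2)$.

The hypergeometric criterion is special to our curve. We do not prove Conjecture~\ref{conj:main}, or the conjecture of David and Weston, for any curve.

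David and Weston also asked about companion forms at primes with $a_p(E)\neq\pm1$. Here a \emph{companion form} for the newform $f_E=\sum a_nq^n$ is a mod $p$ eigenform $\sum b_nq^n$ of weight $p-1$ and the same level with $n^2b_n\equiv na_n$ for all $n$. Theorem~\ref{thm:main} has the following consequences.

\begin{theorem}\label{thm:app}
Let $E$ be as in Theorem~\ref{thm:main}. The following hold for all $p$ in a set of ordinary primes of lower density at least $43/450$.
\begin{enumerate}
\item The least degree of an extension $K/\Q_p$ with $E(K)[p]\neq0$ is $p-1$.
\item The form $f_E$ has no companion form modulo $p$.
\item No lift of $E[p]$ to characteristic zero becomes a direct sum of two characters on a decomposition group at $p$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:tame} states the hypergeometric criterion and gives some examples, and Section~\ref{sec:lifts} proves it. In Section~\ref{sec:moments} we construct the sequence and estimate it at the finite places. Theorem~\ref{thm:main} is proved in Section~\ref{sec:analytic} and Theorem~\ref{thm:app} in Section~\ref{sec:app}.

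\section{Tame and wild primes}\label{sec:tame}

We first recall the link with canonical lifts; compare \cite[Section 3]{DW} and \cite{Garnek}.

\begin{lemma}\label{lem:ST}
Let $p\geq5$ be a prime of good ordinary reduction for $E$. The following are equivalent:
\begin{enumerate}
\item $p$ is tame for $E$;
\item $E$ has a point of order $p$ over an unramified extension of $\Q_p$;
\item $E$ agrees modulo $p^2$ with the canonical lift of its reduction.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cO$ be the ring of Witt vectors of $\bar\F_p$. By Serre--Tate theory \cite[Theorem 2.1]{KatzST}, the lifts of the reduction to $\cO/p^r$ are classified by a parameter in $(1+p\cO)/(1+p^r\cO)$, and the canonical lift has parameter $1$. If $q_E\in1+p\cO$ is the parameter of $E$, then the class of
\[
0\to\mu_p\to E[p]\to\Z/p\to0
\]
over $\cO[1/p]$ is the Kummer class of $q_E$. Thus each of (1) and (2) says that $q_E$ is a $p$-th power, that is, that $q_E\equiv1\pmod{p^2}$.
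\end{proof}

From now until Section~\ref{sec:app}, $E$ is the curve $y^2+3xy-y=x^3$. Its $j$-invariant $-3^3\cdot17^3/2$ is not an integer, so it does not have complex multiplication. Any other curve in Theorem~\ref{thm:main} is therefore isogenous over $\Q$ to a quadratic twist of $E$, and has the same wild primes with finitely many exceptions. So it suffices to treat $E$.

Write $(x)_i=x(x+1)\cdots(x+i-1)$. To each of the two classes of primes $p\geq5$ modulo $6$ we attach parameters as follows.
\begin{equation}\label{eq:table}
\begin{array}{c|ccc|c}
p\bmod 6&a&b&\sigma=a+2b&l=p/6+1-\sigma\\ \hline
5&1/6&1/3&5/6&(p+1)/6\\
1&5/6&2/3&13/6&(p-7)/6
\end{array}
\end{equation}
Set
\[
S_p=\sum_{i=0}^{l}\frac{(\sigma-1)_i\,(a)_i\,(b)_i}{i!\,(a+b)_i^2}\in\Z_{(p)}.
\]
The next proposition is proved in Section~\ref{sec:lifts}.

\begin{proposition}\label{prop:criterion}
An ordinary prime $p\geq5$ is tame for $E$ if and only if $S_p\equiv0\pmod p$.
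\end{proposition}

For example, $5$, $7$, $11$ and $13$ are ordinary, and
\[
S_5=\frac{26}{27},\qquad S_7=1,\qquad S_{11}=\frac{11\cdot568}{6561},\qquad S_{13}=\frac{313}{243}.
\]
So $5$, $7$ and $13$ are wild and $11$ is tame. As a check, $j(E)\equiv43\pmod{11^2}$ is a root modulo $11^2$ of the class polynomial $X^2+117964800X-5120^3$ of discriminant $-35=a_{11}(E)^2-4\cdot11$.

\section{Canonical lifts modulo $p^2$}\label{sec:lifts}

Fix $p\geq5$ and put $m_1=\lfloor p/3\rfloor$ and $m_2=\lfloor2p/3\rfloor$, so that $m_1+m_2=p-1$. Our curve is the fibre at $t=-1$ of the family
\[
E_t:\ y^2+3xy+ty=x^3,
\]
which has discriminant $27t^3(1-t)$. An elliptic curve with a point of order $3$ over a local $\Z[1/3]$-algebra has an equation $y^2+a_1xy+a_3y=x^3$, with the point at $(0,0)$, which is unique up to scaling. When $a_1$ is a unit, the pair is therefore classified by $t=27a_3/a_1^3$. The Hasse invariant of $E_t$ is
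\[
\sum_{i\leq m_1}\frac{(3i)!}{i!^3}\Bigl(\frac t{27}\Bigr)^i\equiv h(t):=\sum_i\binom{m_1}{i}\binom{m_2}{i}t^i\pmod p .
\]
For the Tate curve with a point of $\mu_3$ one has (see \cite{BBG})
\[
t=s^{-3},\qquad s=1+9q\prod_{n\geq1}\frac{(1-q^{9n})^3}{(1-q^n)^3}.
\]
Here $s$ is a coordinate on the genus zero curve $X_0(9)$ over $\Z[1/3]$, and $s=\infty$ is a cusp.

Division by the canonical subgroup defines a lift $\varphi$ of Frobenius on the $p$-adic completion of $\Z_p[t,1/(t(1-t)h(t))]$. It acts on $q$-expansions by $q\mapsto q^p$; see \cite[Chapter 3]{KatzMF}. Write
\[
\varphi(t)\equiv t^p(1+pu)\pmod{p^2},\qquad u\in\F_p[t,1/(t(1-t)h(t))].
\]
We first bound the poles of $u$. For the $j$-function such bounds go back to Koike \cite{Koike}.

\begin{lemma}\label{lem:poles}
The function $hu$ is a polynomial of degree at most $m_2$.
\end{lemma}
\begin{proof}
Put $f=s-1$ and write $f(q^p)=f(q)^p(1+pv)$. Since
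\[
\log\frac{1-x^p}{(1-x)^p}=p\sum_{p\nmid i}\frac{x^i}{i},
\]
we have
\[
v\equiv \text{constant}+3\sum_{n\geq1}\Bigl(\sum_{i\mid n}i^{p-2}\Bigr)(q^{9n}-q^n)\pmod p.
\]
The sum over $n$ is a difference of two Eisenstein series, and is a holomorphic form of weight $p-1$ on $\Gamma_0(9)$ with integer coefficients. The Hasse invariant has weight $p-1$ and $q$-expansion $1$. Its zeros on $X_0(9)$ are simple, since there are no elliptic points. Hence $v$ reduces to a rational function of $s$ whose only poles are at most simple poles at supersingular points.

Now $s(q^p)=s^p+p\bigl(C(s)+(s-1)^pv\bigr)$, where $C(s)=(1+(s-1)^p-s^p)/p$ is an integer polynomial of degree $p-1$. Thus
\[
u=-3s^{-p}\bigl(C(s)+(s-1)^pv\bigr).
\]
This has a pole of order at most $p+1$ at $s=0$, at most simple poles at the other supersingular points, and no further poles. The map $t=s^{-3}$ is \'etale away from $0$ and $\infty$. So $hu$ is a polynomial in $t$ of degree at most $m_1+\lfloor(p+1)/3\rfloor=m_2$.
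\end{proof}

This is enough to identify $u$ as a Pad\'e approximant of the logarithm.

\begin{lemma}\label{lem:pade}
We have $hu=-g$ in $\F_p[t]$, where
\[
g(t)=\sum_{i\neq j}(-1)^{i+j}\binom{m_1}{i}\binom{m_2}{j}\frac{t^j-t^i}{i-j}\in\Z_{(p)}[t].
\]
\end{lemma}
\begin{proof}
Put $z=1-t=27q+\cdots$, so that $\Z_p[[z]]=\Z_p[[q]]$. Modulo $z^p$ the series $\log t$ is $p$-integral and $t(q^p)\equiv1$. Hence $u\equiv(t^{-p}-1)/p\equiv-\log t$ modulo $(p,z^p)$. On the other hand,
\[
g(t)-h(t)\log t=\int_t^1(1-w)^{m_1}\Bigl(1-\frac tw\Bigr)^{m_2}\frac{dw}{w}
\]
vanishes at $t=1$ to order $m_1+m_2+1=p$. So $g+hu\in\F_p[t]$ is divisible by $z^p$. By Lemma~\ref{lem:poles} its degree is at most $m_2<p$, so it is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Let $t_0\in\Z_p$ be the parameter of the canonical lift of $E$ modulo $p$, taken with the lift of the point $(0,0)$. The reduction is defined over $\F_p$, so this point of the moduli space is fixed by $\varphi$. Since $t_0\equiv-1\pmod p$, we obtain
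\[
t_0\equiv-\bigl(1+pu(-1)\bigr)\pmod{p^2}.
\]
As $h(-1)$ is a unit, Lemmas~\ref{lem:ST} and~\ref{lem:pade} show that $p$ is tame if and only if $g(-1)\equiv0\pmod p$.

By definition $g(-1)=\sum_{\nu\text{ odd}}2\gamma_\nu/\nu$, where
\[
\sum_\nu\gamma_\nu w^\nu=(1-w)^{m_1}(1+w^{-1})^{m_2}=w^{-m_2}(1+w)^{m_2-m_1}(1-w^2)^{m_1}.
\]
Expanding the last expression and using $\sum_j(-1)^j\binom nj/(x+j)=n!/(x)_{n+1}$ gives
\[
g(-1)=m_1!\sum_{r\not\equiv m_2\bmod 2}\binom{m_2-m_1}{r}\Big/\Bigl(\frac{r-m_2}{2}\Bigr)_{m_1+1}.
\]
The first term is a $p$-adic unit. If $p=6m-1$, then $r=2i$ with $0\leq i\leq m=l$. If $p=6m+1$, then $r=2i+1$ with $0\leq i\leq m-1=l$. The ratio of the term of index $i$ to the first term is, respectively,
\[
\frac{(-m)_i(\frac12-2m)_i(\frac12-m)_i}{i!\,(\frac12)_i^2}
\qquad\text{or}\qquad
\frac{(1-m)_i(\frac12-2m)_i(\frac12-m)_i}{i!\,(\frac32)_i^2}.
\]
Modulo $p$ we have $m\equiv1/6$ in the first case and $m\equiv-1/6$ in the second, so these ratios reduce to the terms of $S_p$.
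\end{proof}

\section{Hypergeometric moments}\label{sec:moments}

Fix one row of \eqref{eq:table}. Let $\cP$ be the corresponding class of primes $p\geq5$ and let $\cP'$ be the other class. From now on $a$, $b$ and $\sigma$ keep the values in this row, whichever prime is being considered. Implied constants are absolute unless indicated.

Define an operator on $\Q[k]$ by
\[
(\cD P)(k)=(k+a)(k+b)^2P(k+1)-k^3P(k).
\]
The leading term of $\cD k^j$ is $(j+\sigma)k^{j+2}$. So the cokernel of $\cD$ has basis $1,k$, and there is a unique linear form $L:\Q[k]\to\Q$ with
\[
L\circ\cD=0,\qquad L(1)=0,\qquad L(k)=1.
\]
By induction,
\begin{equation}\label{eq:trivial}
(\sigma)_{j-1}\,L(k^j)\in\Z[1/6]\qquad(j\geq1).
\end{equation}
For $n\geq1$ set
\[
R_n=(k+a)_n(k+b)_{2n}^2,\qquad \lambda_n=L(R_n),\qquad H_n=\frac{(a)_n^3\,(b)_{2n}^6}{(\sigma)_{5n}},\qquad c_n=\frac{\lambda_n^2}{H_n}.
\]
We will apply the product formula to $c_n$.

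For $p\geq5$, let $\bar A,\bar B\in[1,p]$ be the integers congruent to $a,b$ modulo $p$. Then
\[
\bar A=a+\alpha p,\quad \bar B=b+\beta p,\qquad
(\alpha,\beta)=\begin{cases}(1/6,1/3)&p\in\cP,\\(5/6,2/3)&p\in\cP'.\end{cases}
\]

We need some identities for factorial series. Write $\Delta F(k)=F(k+1)-F(k)$, and let $\Res$ denote the coefficient of $k^{-1}$ in an expansion at infinity. For $r\in\Z$ let $\br r$ be the rational function $\Gamma(k)/\Gamma(k+r)$. Then $\Delta\br r=-r\br{r+1}$, and $\Res\br r$ is $1$ for $r=1$ and $0$ otherwise. For all integers $X,Y$ we have, in $\Z((1/k))$,
\begin{align}
\br X\br Y&=\sum_{i\geq0}i!\binom{-X}{i}\binom{-Y}{i}\br{X+Y+i},\label{eq:product}\\
\br X\big|_{k\mapsto k+Y}&=\sum_{i\geq0}i!\binom{-X}{i}\binom{Y}{i}\br{X+i}.\label{eq:shift}
\end{align}
For $X,Y\leq0$ these are the usual rules for falling factorials. They follow in general because the coefficients of $k^X\br X$ are polynomials in $X$.

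The next lemma is the only place where tameness enters.

\begin{lemma}\label{lem:cancel}
Let $p\in\cP$ with $p\geq13$ be tame for $E$. Then $L(R)\in\Z_{(p)}$ for every $R\in\Z_{(p)}[k]$ of degree at most $p+l$.
\end{lemma}
\begin{proof}
For $0\leq j\leq p+l-2$ the number $j+\sigma$ is a unit at $p$, except that $l-1+\sigma=p/6$. The module of polynomials in question is thus spanned over $\Z_{(p)}$ by $1$, $k$, $k^{l+1}$ and polynomials $\cD k^j$. Moreover, there is a monic $P\in\Z_{(p)}[k]$ of degree $l-1$ with
\[
\cD P=\frac p6k^{l+1}+r_1k+r_0,\qquad r_0,r_1\in\Z_{(p)}.
\]
Then $L(k^{l+1})=-6r_1/p$, and we must show that $r_1\equiv0\pmod p$.

In this proof write $A=\bar A$, $B=\bar B$ and $\Pi=(k)_A(k)_B^2$. The degree of $\Pi$ is $e=p+1-l$. Since $\Pi(k+1)/\Pi(k)=(k+A)(k+B)^2/k^3$, the polynomial $F=P\Pi-(k)_p$ satisfies
\[
\Delta F\equiv(r_1k+r_0)\,\Pi/k^3\pmod p.
\]
As $P\Pi$ is monic of degree $p$, we have $\deg F<p$. Hence $F$ modulo $p$ has degree at most $e-1$, and its coefficient of $k^{e-1}$ is $r_1/(e-1)$. It follows that
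\[
\frac{r_1}{e-1}\equiv\Res\frac F\Pi=-\Res\frac{(k)_p}{\Pi}\pmod p.
\]
Two applications of \eqref{eq:product} give
\[
\frac1\Pi=\bigl(\br A\br B\bigr)\br B=\sum_{i,j\geq0}\frac{(A)_i(B)_i}{i!}\,\frac{(A+B+i)_j(B)_j}{j!}\,\br{e+i+j}.
\]
For $r\geq0$, $\Res\bigl((k)_p\br r\bigr)$ is $1$ if $r=p+1$ and $0$ otherwise. So only the terms with $i+j=l$ contribute, and
\[
\Res\frac{(k)_p}{\Pi}=\frac{(B)_l(A+B)_l}{l!}\sum_{i=0}^l\frac{(-l)_i(A)_i(B)_i}{i!\,(A+B)_i(1-B-l)_i}.
\]
All the denominators are units at $p$. Since $-l\equiv\sigma-1$ and $1-B-l=A+B-p$, the sum is congruent to $S_p$. It vanishes modulo $p$ by Proposition~\ref{prop:criterion}.
\end{proof}

The cancellation is already visible at the tame prime $11$. For $\sigma=5/6$ one finds $L(k^2)=-4/15$, $L(k^3)=1/45$ and $L(k^4)=2/255$. Of the primes $5$, $11$, $17$ which \eqref{eq:trivial} allows in the denominators, only $11$ is missing.

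The remaining estimates hold whether or not $p$ is tame. For $p\geq5$ we obtain them by approximating $a,b$ by the positive integers
\begin{equation}\label{eq:AB}
A=a+\alpha p^{2M+1},\qquad B=b+\beta p^{2M+1}\qquad(M\geq1).
\end{equation}
Let $\lambda_n(A,B)$ be defined like $\lambda_n$, with $(A,B)$ in place of $(a,b)$ in both $\cD$ and $R_n$. It is a rational function of $(A,B)$ which is regular at $(a,b)$, so it tends $p$-adically to $\lambda_n$ as $M\to\infty$. Put
\[
e=A+2B,\qquad \Pi=(k)_A(k)_B^2,\qquad G=(k+1)_{A+n-1}(k+1)_{B+2n-1}^2,
\]
and let $F$ be any polynomial with $\Delta F=G$. Then
\begin{equation}\label{eq:residue}
\lambda_n(A,B)=(e-1)\Res(F/\Pi).
\end{equation}
Indeed, for these parameters $\Delta(P\Pi)=(\cD P)\Pi/k^3$ and $G=R_n\Pi/k^3$. The linear form $R\mapsto(e-1)\Res\bigl(\Delta^{-1}(R\Pi/k^3)/\Pi\bigr)$ therefore kills the image of $\cD$. By comparing degrees, it takes the values $0$ and $1$ on $1$ and $k$.

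\begin{lemma}\label{lem:crude}
For every prime $p$ we have $v_p(c_n)\log p\geq-O(\log(np))$.
\end{lemma}
\begin{proof}
Suppose first that $p\geq5$. Expand the three factors of $G$ by \eqref{eq:shift} and multiply them by \eqref{eq:product}. Obtain $F$ by replacing each $\br r$ with $\br{r-1}/(1-r)$, and multiply by $1/\Pi=\br A\br B\br B$ using \eqref{eq:product} three more times. This expresses $\Res(F/\Pi)$ as an integer combination of numbers
\[
\frac{i_1!\cdots i_8!}{e+j},\qquad i_1+\cdots+i_8=5n-1,\quad -1\leq j\leq5n-2.
\]
For large $M$ we have $v_p(e+j)=v_p(\sigma+j)$. By \eqref{eq:residue} and Legendre's formula,
\[
v_p(\lambda_n)\geq\frac{5n}{p-1}-O\Bigl(\frac{\log(np)}{\log p}\Bigr).
\]
Counting multiples of powers of $p$ gives $v_p(H_n)=10n/(p-1)$ with an error of the same size. This proves the lemma for $p\geq5$.

Next let $p=3$ and put $X=3k$. Then $27\cD X^j\in\Z_{(3)}[X]$ has the unit leading coefficient $3(j+\sigma)$, so $L$ maps $\Z_{(3)}[X]$ to $\Z_{(3)}$. Hence $v_3(\lambda_n)\geq-5n$, while $v_3(H_n)=-10n$.

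Finally let $p=2$. Since $v_2(H_n)=14n+O(\log 2n)$, we need $v_2(\lambda_n)\geq7n-O(\log 2n)$. Work in $\Q_2[\varepsilon]/(\varepsilon^2)$, where $v_2$ denotes the least valuation of the two coordinates. Put
\[
k_j=\varepsilon-b-j,\qquad w_j=\frac{(b-\varepsilon)_j^3}{(1+b-a-\varepsilon)_j\,(1-\varepsilon)_j^2},\qquad \Lambda(R)=\sum_{j\geq0}w_jR(k_j).
\]
As $b\in\Z_{(2)}$ and $v_2(a)=-1$, we have $v_2(w_j)\geq2j-O(\log(j+2))$. So the series converges for every polynomial $R$. The relations
\[
w_{j+1}(k_{j+1}+a)(k_{j+1}+b)^2=w_jk_j^3,\qquad (k_0+b)^2=0
\]
show that $\Lambda(\cD P)$ telescopes to zero.

The polynomial $Q_N=(k+b+1)_N^2/N!^2$ vanishes at $k_1,\dots,k_N$, and $v_2(Q_N(k_j))\geq-O(\log j)$ for $j>N$. Thus as $N\to\infty$ we have $\Lambda((k+b)Q_N)\to\varepsilon$, while the constant coordinate of $\Lambda(Q_N)$ tends to $1$. The two coordinates of $\Lambda$ are therefore independent linear forms on the cokernel of $\cD$, and $L$ is a $\Q_2$-linear combination of them.

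For $j<2n$ we have $R_n(k_j)=0$. For $j\geq2n$ we have $v_2(R_n(k_j))\geq-n+4n-O(\log j)$. Hence $v_2(\Lambda(R_n))\geq7n-O(\log 2n)$, as required.
\end{proof}

For primes comparable to $n$ we need a sharper estimate. Write
\[
\bar A+n=pd_1+A_1,\qquad \bar B+2n=pd_2+B_1,\qquad 1\leq A_1,B_1\leq p,
\]
and set $d=d_1+2d_2$. Let $\delta_1$ be $1$ if $A_1+2B_1\leq p+1$, and $0$ otherwise. Let $\delta_2$ be $1$ if $p\in\cP'$, and $0$ otherwise.

\begin{lemma}\label{lem:sharp}
Fix $Y\geq1$. If $p$ is sufficiently large in terms of $Y$ and $n\leq Yp$, then
\[
v_p(\lambda_n)\geq d-2+\delta_1+\delta_2.
\]
If in addition $d=0$, then $v_p(\lambda_n)\geq-1$.
\end{lemma}
\begin{proof}
By \eqref{eq:residue} it suffices to prove these bounds for $\Res(F/\Pi)$, for every $M$. We take $F(0)=0$ and sort the poles into residue classes modulo $p$. This is an elementary form of Dwork's Frobenius operator \cite{Dwork}.

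For an integer $X\geq1$ write $X=p(X'-1)+\bar X$ with $1\leq\bar X\leq p$. Let $\kappa$ be a variable. For $0\leq j\leq p-1$, removing the factors $p(\kappa+1),\dots,p(\kappa+X'-1)$ gives
\[
(j+1+p\kappa)_{X-1}=p^{X'-1}(\kappa+1)_{X'-1}\,W_{j,X}(p\kappa)
\]
with $W_{j,X}\in\Z[z]$. For $1\leq r\leq p$, completing $(r+p\kappa)_X$ to $(r+p\kappa)_{pX'}$ gives
\[
\frac1{(r+p\kappa)_X}=\frac{V_{r,X}(p\kappa)}{p^{X'}(\kappa+1)_{X'}}
\]
with $V_{r,X}$ a rational function lying in $\Z_p[[z]]$. By Wilson's theorem,
\[
W_{j,X}(0)\equiv(-1)^{X'-1}(j+1)_{\bar X-1},\qquad V_{r,X}(0)\equiv(-1)^{X'}(r+\bar X)_{p-\bar X}\pmod p.
\]
Define
\[
W=\sum_{j=0}^{p-1}W_{j,A+n}W_{j,B+2n}^2=\sum_{i\geq0}W_iz^i,\qquad
V=\sum_{r=1}^pV_{r,A}V_{r,B}^2=\sum_{i\geq0}V_iz^i.
\]
Modulo $p$, the numbers $W_0$ and $V_0$ are sums over $\F_p$ of polynomials of degrees $A_1+2B_1-3$ and $3p-\bar A-2\bar B$. Such a sum vanishes if the degree is less than $p-1$. For $p\in\cP'$ the second degree is $5p/6-\sigma$. Hence
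\begin{equation}\label{eq:constant}
v_p(W_0)\geq\delta_1,\qquad v_p(V_0)\geq\delta_2.
\end{equation}

All poles of $F/\Pi$ are integers, so
\[
\Res\frac F\Pi=p\sum_{r=1}^p\sum_{m\in\Z}\res_{\kappa=m}\frac{F(r+p\kappa)}{\Pi(r+p\kappa)}.
\]
We may replace the numerator by $F(p+p\kappa)$. Indeed, the difference is the sum of the $G(j+p\kappa)$ for $r\leq j\leq p-1$. For such $j$, every multiple of $p$ in $[r,r+X-1]$ lies in $[j+1,j+X-1]$, so $G(j+p\kappa)/\Pi(r+p\kappa)$ has no pole at an integer.

Put
\[
e'=A'+2B',\quad \tilde\Pi=(\kappa)_{A'}(\kappa)_{B'}^2,\quad \tilde G=(\kappa+1)_{A'+d_1-1}(\kappa+1)_{B'+d_2-1}^2.
\]
Then
\[
F(p+p\kappa)-F(p\kappa)=p^{e'+d-3}W(p\kappa)\tilde G(\kappa),\qquad
\sum_{r=1}^p\frac1{\Pi(r+p\kappa)}=\frac{V(p\kappa)}{p^{e'}\tilde\Pi(\kappa+1)}.
\]
Let $F_i$ be the polynomial in $\kappa$ with $\Delta F_i=\kappa^i\tilde G$ and $F_i(0)=0$. The series $V(p\kappa)$ and its derivatives converge on $\Z_p$, so we may take residues term by term. After replacing $\kappa$ by $\kappa-1$ we obtain
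\begin{equation}\label{eq:frobenius}
\Res\frac F\Pi=p^{d-2}\sum_{i,j\geq0}p^{i+j}W_iV_j\,\rho_{ij},\qquad
\rho_{ij}=\Res\frac{F_i(\kappa)(\kappa-1)^j}{\tilde\Pi(\kappa)}.
\end{equation}

It remains to bound the denominator of $\rho_{ij}$. The degree of $F_i$ is $e'+d+i-2$, and $\rho_{ij}$ is an integer combination of its top $N=d+i+j$ coefficients. Solving $\Delta F_i=\kappa^i\tilde G$ from the top down shows that these have a common denominator which is a product of at most $N$ consecutive positive integers $e'+m$, with $|m|\leq N+1$. By \eqref{eq:AB},
\[
6(e'+m)=(6m+c)+(18-c)p^{2M},\qquad c\in\{5,13\}.
\]
If $|6m+c|<p^{2M}$, this has the valuation of the non-zero integer $6m+c$. Otherwise its absolute value is at most $14|6m+c|$. In either case $p^{v_p(e'+m)}\leq200(N+2)$, and so
\[
v_p(\rho_{ij})\geq-\frac N{p-1}-\frac{\log(200(N+2))}{\log p}.
\]
Now $d\leq5Y+3$. For $p$ large in terms of $Y$, the right side therefore exceeds $-1$ when $i+j\leq4$, and exceeds $-(i+j)/2$ when $i+j>4$. Thus
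\[
v_p(p^{i+j}\rho_{ij})\geq\min(i+j,2).
\]
With \eqref{eq:constant}, this shows that each term of the sum in \eqref{eq:frobenius} has valuation at least $\delta_1+\delta_2$. If $d=0$, then $\rho_{00}=0$ by comparing degrees, so each term has valuation at least $1$.
\end{proof}

\section{Counting wild primes}\label{sec:analytic}

We begin with the infinite place.

\begin{lemma}\label{lem:arch}
We have $|c_n|\leq \exp(o(n))$. For large $n$, at least one of $c_n$ and $c_{n+1}$ is non-zero.
\end{lemma}
\begin{proof}
Let $R=(k+a)_{n_1}(k+b)_{n_2}(k+b)_{n_3}$ and $(x_1,x_2,x_3)=(a+n_1,b+n_2,b+n_3)$. Then $\cD R=RQ$, where $Q$ is the quadratic polynomial
\[
Q=(k+x_1)(k+x_2)(k+x_3)-k^3.
\]
So $L(RQ)=0$. Increasing $n_i$ by one therefore transforms the vector $(L(R),L(kR))$ by the matrix of multiplication by $k+x_i$ on $\Q[k]/(Q)$, written by rows in the basis $1,k$. This matrix is invertible since $Q(-x_i)=x_i^3\neq0$. As the initial vector is $(0,1)$, the vector
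\[
\mathbf w_n=\bigl(\lambda_n,\ L(kR_n)/n\bigr)
\]
is never zero.

Passing from $R_n$ to $R_{n+1}$ takes five such steps. In each of them $(x_1,x_2,x_3)=(n,2n,2n)+O(1)$, so that $n^{-3}Q(n\kappa)=5\kappa^2+8\kappa+4+O(1/n)$. Hence
\[
\mathbf w_{n+1}=n^5\bigl(T+O(1/n)\bigr)\mathbf w_n,
\]
where $T$ is the matrix of multiplication by $\xi=(\kappa+1)(\kappa+2)^4$ on $\R[\kappa]/(5\kappa^2+8\kappa+4)$ in the basis $1,\kappa$. Taking $\kappa=(-4+2i)/5$ gives
\[
\xi=\frac{64(-41+38i)}{5^5},\qquad|\xi|^2=\frac{2^{12}}{5^5}.
\]
The eigenvalues of $T$ are $\xi$ and $\bar\xi$, so $T$ has operator norm $|\xi|$ for a suitable norm. Thus
\[
2\log|\lambda_n|\leq10\log n!+n\log(2^{12}/5^5)+o(n).
\]
By Stirling's formula the right side is $\log H_n+o(n)$, which proves the first claim.

Since $\xi$ is not real, the upper right entry of $T$ is non-zero. If $n$ is large and $\lambda_n=0$, then $\mathbf w_n\neq0$ forces $\lambda_{n+1}\neq0$.
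\end{proof}

We next express the estimates of Section~\ref{sec:moments} in terms of $z=30n/p$. Let
\[
U=\bigcup_{m\geq0}\bigl(30m+((13,19)\cup(31,37))\bigr),\quad
U'=\bigcup_{m\geq0}\bigl(30m+((11,17)\cup(23,29))\bigr).
\]

\begin{lemma}\label{lem:steps}
Fix $Y\geq1$ and let $n$ be large. For all but $O_Y(1)$ primes $p>n/Y$, the valuation $v_p(c_n)$ is at least the value in the following table. The exceptional primes are $O(n)$.
\[
\begin{array}{c|c|c}
\text{class of }p&z=30n/p&\text{lower bound}\\ \hline
\cP&z<1\ \text{ or }\ 7<z<10&0\\
\cP&1<z<7&1\text{ if $p$ is tame, }-1\text{ otherwise}\\
\cP&z>10&-2-\mathbf 1_U(z)\\
\cP'&z<5&0\\
\cP'&z>5&-2-\mathbf 1_{U'}(z)
\end{array}
\]
\end{lemma}
\begin{proof}
We discard the primes for which $30n$ is within $100$ of a multiple of $p$. There are $O_Y(1)$ of them. For the others, put
\[
\theta=\alpha+n/p,\qquad \omega=\lfloor\{\theta\}+2\{2\theta\}\rfloor=\lfloor5\theta\rfloor-\lfloor\theta\rfloor-2\lfloor2\theta\rfloor\in\{0,1,2\}.
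\]
These floor functions jump only at integer values of $z$. So for the remaining primes
\[
d_1=\lfloor\theta\rfloor,\qquad d_2=\lfloor2\theta\rfloor-\delta_2,
\]
and $\delta_1=1$ exactly when $\omega=0$. No factor of $(a)_n$, $(b)_{2n}$ or $(\sigma)_{5n}$ is divisible by $p^2$. Counting the factors divisible by $p$ gives
\[
v_p((a)_n)=d_1,\qquad v_p((b)_{2n})=d_2,\qquad v_p((\sigma)_{5n})=\lfloor5\theta\rfloor-4\delta_2=d+\omega-2\delta_2.
\]
Hence $v_p(H_n)=2d-\omega+2\delta_2$, and Lemma~\ref{lem:sharp} yields
\[
v_p(c_n)\geq-4+2\delta_1+\omega.
\]
The right side is $-3$ if $\omega=1$ and $-2$ otherwise. Now $\omega=1$ exactly when $30\theta$ lies in $(6,12)\cup(18,24)$ modulo $30$. Since $30\theta=z+5$ on $\cP$ and $30\theta=z+25$ on $\cP'$, we obtain the third and fifth rows.

In the other rows $d=0$. If $p\in\cP$ and $z<1$, or if $p\in\cP'$ and $z<5$, then $(\sigma)_{5n}$ and $H_n$ are units, and $v_p(\lambda_n)\geq0$ by \eqref{eq:trivial}. If $p\in\cP$ and $1<z<10$, then $v_p(\lambda_n)\geq-1$ by Lemma~\ref{lem:sharp}, while $v_p(H_n)$ is $-1$ for $z<7$ and $-2$ for $z>7$. Finally, if $z<7$ then $\deg R_n=5n\leq p+l$. So for tame $p\in\cP$ in this range, Lemma~\ref{lem:cancel} gives $v_p(\lambda_n)\geq0$.
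\end{proof}

For $x>0$ let $\Theta(x)$ be the sum of $\log p$ over the primes $p\in\cP$ with $x/7<p\leq x$ which are wild or supersingular for $E$.

\begin{proposition}\label{prop:window}
As $x\to\infty$ we have $\Theta(x)\geq\bigl(\frac{43}{1050}-o(1)\bigr)x$.
\end{proposition}
\begin{proof}
Changing $x$ by $O(1)$ changes $\Theta(x)$ by $O(\log x)$. By Lemma~\ref{lem:arch} we may therefore assume that $x=30n$ with $c_n\neq0$. The product formula and the same lemma give
\[
\sum_pv_p(c_n)\log p=\log|c_n|\leq o(n).
\]
Fix $Y\geq1$ and let $n\to\infty$. By Lemma~\ref{lem:crude}, the primes $p\leq n/Y$ contribute at least $-O(n/Y)$ to the sum, and the exceptional primes of Lemma~\ref{lem:steps} contribute at least $-o(n)$. By the prime number theorem for progressions modulo $6$, the sum of $\log p$ over the primes in one class with $z_1<z<z_2$ is asymptotic to $15n(1/z_1-1/z_2)$. Lemma~\ref{lem:steps} thus gives
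\begin{equation}\label{eq:final}
15n\Bigl(\frac67-\frac2{10}-\frac25-J\Bigr)-2\Theta(30n)\leq O(n/Y)+o(n),
\end{equation}
where
\[
J=\int_U\frac{dz}{z^2}+\int_{U'}\frac{dz}{z^2}=\sum_{r\in\{11,13,23,31\}}\ \sum_{m\geq0}\frac6{(r+30m)(r+30m+6)}.
\]
For the terms with $m\geq1$ we use $w(w+6)>(w-12)(w+18)$ with $w=r+30m$. The resulting series telescope, and
\[
J<\frac6{187}+\frac6{247}+\frac6{667}+\frac6{1147}+\frac15\Bigl(\frac1{29}+\frac1{31}+\frac1{41}+\frac1{49}\Bigr)<0.093<\frac7{75}.
\]
Since $15(\frac67-\frac35-\frac7{75})=\frac{86}{35}$ and $Y$ is arbitrary, \eqref{eq:final} shows that $\Theta(30n)\geq(\frac{43}{35}-o(1))n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:window} at $x,x/7,x/7^2,\dots$ and add. The sum of $\log p$ over the wild or supersingular primes $p\leq x$ in $\cP$ is then at least
\[
\Bigl(\frac76\cdot\frac{43}{1050}-o(1)\Bigr)x=\Bigl(\frac{43}{900}-o(1)\Bigr)x.
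\]
So there are at least $(\frac{43}{900}-o(1))x/\log x$ such primes. As $E$ does not have complex multiplication, its supersingular primes have density zero \cite{Serre}. Since $\cP$ was either of the two classes modulo $6$, the theorem follows.
\end{proof}

\section{Local torsion and companion forms}\label{sec:app}

For a curve without complex multiplication, $E[p]$ is irreducible for all but finitely many $p$. Theorem~\ref{thm:app} is therefore a consequence of Theorem~\ref{thm:main} and the following standard properties of wild primes. For the first, compare \cite{Garnek}.

\begin{proposition}
Let $E$ be an elliptic curve over $\Q$ and let $p$ be a wild prime for which $E[p]$ is irreducible. Then statements (1), (2) and (3) of Theorem~\ref{thm:app} hold at $p$.
\end{proposition}
\begin{proof}
By the proof of Lemma~\ref{lem:ST}, inertia at $p$ acts on $E[p]$ through the whole group
\[
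\begin{pmatrix}\F_p^\times&\F_p\\0&1\end{pmatrix}.
\]
The non-zero points of the canonical subgroup form a single Galois orbit over $\Q_p$, of size $p-1$. Every other non-zero point has an orbit of size $p$ under inertia. This proves (1).

If $f_E$ has a companion form modulo $p$, then $E[p]$ is tamely ramified at $p$; this is the easier half of the criterion of Gross \cite[Section 13]{Gross}. This proves (2).

Finally, if a lift of $E[p]$ were a sum of two characters on a decomposition group at $p$, then inertia would act on it, and hence on $E[p]$, through an abelian group. The group above is not abelian, which proves (3).
\end{proof}

Greenberg asked whether the $p$-adic representation of an ordinary newform of weight at least $2$ can split at $p$ without complex multiplication; see \cite{GV}. By (3), at the primes of Theorem~\ref{thm:app} there is no such form congruent to $f_E$, of any weight or level.

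\end{document}
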